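\documentclass[10pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent \textbf{#1.} }{\ $\Box$\medskip}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\hE}{\hat{\mathbb{E}}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\T}{\mathcal{T}}

\begin{document}

\title{Failure of the Comparison Principle for Smooth Bellman Equations and of
Weak Uniqueness for Planar Diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a $C^{\infty}$ function $F$, convex and uniformly elliptic in its
matrix variable, for which the equation
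\[
\partial_{t}u+F(D_{x}^{2}u,t,x)=0,\qquad (t,x)\in(0,1)\times\R^{2},
\]
has two bounded viscosity solutions with the same smooth terminal value. The
nonlinear Feynman-Kac formula represents only the largest solution. The
construction also gives a smooth uniformly elliptic Bellman equation in $\R^{3}$
without uniqueness. Finally, it gives a uniformly non-degenerate SDE in the plane,
smooth in space at every time, for which weak uniqueness fails from every
starting point.
\end{abstract}

\textbf{MSC-classification}: 60H10, 60H30, 35D40, 35K55

\section{Introduction}

Peng's time-consistent nonlinear expectations are built from parabolic
equations (see \cite{Peng2005}, \cite{Pbook}). One solves
\begin{equation}
\left\{
\begin{array}{l}
\partial_{t}u+F(D_{x}^{2}u,t,x)=0,\\
u(T,x)=\Phi(x),
\end{array}
\right.  \label{pde}
\end{equation}
and reads $u(t,x)$ as the expectation of $\Phi(X_{T})$ given $X_{t}=x$. A
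sublinear function $F=G(D_{x}^{2}u)$ leads to $G$-expectation and $G$-Brownian
motion.

Hu, Ji, Peng and Song solved BSDEs driven by $G$-Brownian motion in
\cite{HJPS1}, and obtained a comparison theorem and a nonlinear Feynman-Kac
formula in \cite{HJPS2}. Their formula has two halves: the BSDE produces a
viscosity solution of a Bellman equation, and that equation has no other
solution. The second half rests on the comparison principle for viscosity
solutions, which applies because the forward coefficients are Lipschitz. For
more general $F$ this principle, or a structure condition implying it, is taken
as a hypothesis, as in \cite{CSTV} and \cite{GPP}.

This leads to a basic question. \emph{If $F$ is continuous and uniformly
elliptic, does (\ref{pde}) have only one viscosity solution?} The answer is yes
when $F$ does not depend on $(t,x)$, by the method of Jensen \cite{Jensen}. The
standard results for variable coefficients assume an estimate of the type
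\begin{equation}
|F(A,z)-F(A,z^{\prime})|\leq\omega(|z-z^{\prime}|)(1+|A|),\qquad z=(t,x).
\label{modulus}
\end{equation}
Ishii and Lions \cite{IL} allow $\omega(r)=Cr^{\alpha}$ with $\alpha>1/2$. For
convex $F$ any modulus $\omega$ suffices, by the $W^{2,p}$ theory of
\cite{Caf}, \cite{Wang}, \cite{CKS}. Under continuity alone, solutions exist
\cite{CKLS}, and there are a largest and a smallest one \cite{JS}, \cite{K18}.
Nadirashvili \cite{Nad} and Safonov \cite{Saf} showed that uniqueness can fail
for linear elliptic equations in dimension $d\geq3$, but their coefficients are
necessarily discontinuous. To our knowledge the continuous case has remained
open.

We show that the answer is no, even when $d=2$ and $F$ is convex and infinitely
differentiable (Theorem \ref{main}). The Feynman-Kac formula always gives the
largest solution (Theorem \ref{FK}), and in our example it misses the smallest.
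Consequently a time-consistent convex expectation dominated by $G$-expectation
is not determined by its generator, however smooth (Theorem \ref{two}). The
Dirichlet problem for smooth uniformly elliptic Bellman equations in $\R^{3}$
loses uniqueness in the same way (Theorem \ref{elliptic}).

On the way we answer a question about the classical equation
\begin{equation}
dX_{t}=\sqrt{2a(t,X_{t})}\,dW_{t},\qquad X_{s}=x, \label{sde}
\end{equation}
with $a$ bounded, Borel and uniformly positive definite. Weak uniqueness holds
when $d=1$, when $d=2$ and $a$ does not depend on $t$, and when $a$ is continuous
in $x$ uniformly with respect to $t$ (see \cite{K69} and Chapter 7 of \cite{SV};
further cases are in \cite{K04}). It fails for $d\geq3$ by \cite{Nad}. The case
left over is $d=2$ with time-dependent coefficients. We prove that weak
uniqueness fails there, from every starting point, and that $a(t,\cdot)$ can be
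taken smooth for every $t$ (Theorem \ref{weak}). In particular the uniformity in
$t$ cannot be removed from the Stroock-Varadhan theorem.

All the counterexamples come from one construction. Let
$L=\partial_{t}+\tr[aD_{x}^{2}]$ and let $\rho$ solve the forward equation
$L^{\ast}\rho=0$. Then $\int\rho Lu$ depends only on boundary values. We perturb
$a$, $\rho$ and $u$ together, keeping this integral positive and $u$
supercaloric, and sweep almost all of the positive part of $\rho Lu$ into a null
set of times. Five explicit constant states drive the iteration.

The plan of producing nonuniqueness by oscillations on infinitely many scales,
with two approximations of the same coefficient, is due to Nadirashvili and
Safonov. Splittings that reproduce their starting point are a standard tool of
convex integration, see \cite{MS} and, for unbounded laminates, \cite{CFM} and
\cite{AFS}. Pairs that violate integration by parts were used by Zhikov
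\cite{Zh} to exhibit Lavrentiev gaps. What is new here is a joint splitting scheme
for $(\rho,\rho a)$ and the derivatives of $u$. It lets time act as the third
variable and preserves the inequality $\partial_{t}u+\Delta u\leq0$. This
inequality is what makes a smooth convex $F$ possible.

Section 2 collects the known results that we use. Section 3 contains the
construction. Weak solutions of (\ref{sde}) are treated in section 4, and the
Feynman-Kac formula and the comparison principle in section 5.

\section{Preliminaries}

We write $\Sym_{d}$ for the symmetric $d\times d$ matrices, with the Euclidean
norm, and $\mathcal{C}$ for the continuous functions on $\R^{d}$ of polynomial
growth. Periodic means $1$-periodic in each variable, and $\Vert g\Vert_{4}$ is the
$L^{4}$ norm of a periodic function over the unit cube.

Let $\lambda\in(0,1)$. Its value in the examples will be fixed in section 3. Set
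\[
\Gamma=\{\gamma\in\Sym_{d}:\lambda I\leq\gamma\leq4\lambda^{-1}I\},\qquad
G(A)=\frac{1}{2}\max_{\gamma\in\Gamma}\tr[\gamma A].
\]
Let $B$ be the canonical process on $\Omega_{T}=C_{0}([0,T];\R^{d})$. Let
$\mathcal{P}$ be the set of laws under which $B$ is a martingale with
$d\langle B\rangle_{t}=\gamma_{t}dt$ and $\gamma_{t}\in\Gamma$. This set is weakly
compact, and $\hE=\sup_{P\in\mathcal{P}}E_{P}$ is the $G$-expectation. For
$\xi\in L_{G}^{1}(\Omega_{T})$ the map $P\mapsto E_{P}[\xi]$ is continuous on
$\mathcal{P}$. See \cite{DHP} and \cite{DNS} for these facts, and \cite{Pbook} for
$L_{G}^{1}(\Omega_{T})$ and the space $M_{G}^{0}(0,T)$ of simple processes.

\begin{definition}
A function $F:\Sym_{d}\times\R\times\R^{d}\rightarrow\R$ is called a generator
if:
\begin{description}
\item[(H1)] $F(0,t,x)=0$, and for all $A$ and all $A^{\prime}\geq0$,
\[
\lambda\,\tr[A^{\prime}]\leq F(A+A^{\prime},t,x)-F(A,t,x)\leq\lambda^{-1}\tr[A^{\prime}];
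\]
\item[(H2)] $F$ is convex in $A$;
\item[(H3)] $F$ is uniformly continuous on $\{|A|\leq R\}\times\R\times\R^{d}$ for
each $R$.
\end{description}
\end{definition}

Condition (H1) implies that $F$ is dominated by $G$ with room to spare:
\begin{equation}
F(A,t,x)-F(A^{\prime},t,x)\leq G(A-A^{\prime})-\frac{\lambda}{2}|A-A^{\prime}|.
\label{room}
\end{equation}

\begin{definition}
Let $u$ be continuous on $[0,T]\times\R^{d}$ with polynomial growth. It is a
viscosity subsolution of (\ref{pde}) if $u(T,\cdot)\leq\Phi$ and
$\partial_{t}\phi+F(D_{x}^{2}\phi,t,x)\geq0$ whenever $\phi$ is smooth and $u-\phi$
has a local maximum at $(t,x)\in(0,T)\times\R^{d}$. Supersolutions are defined
with minima and the opposite inequalities. A solution is both.
\end{definition}

We call $H$ a \emph{regular Bellman operator} if $H(0,t,x)=0$ and
\[
H(A,t,x)=\max_{p\in\Pi}\Big\{\frac{1}{2}\tr[b(p,t,x)A]-f(p,t,x)\Big\}.
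\]
Here $\Pi$ is a compact subset of a Euclidean space, $b$ is continuous,
$\Gamma$-valued and Lipschitz in $(t,x)\in\R\times\R^{d}$ uniformly in $p$, and $f$
is bounded and uniformly continuous.

\begin{theorem}
\label{bellman} (\cite{K80}, \cite{FS}, \cite{Pham}) Let $H$ be a regular Bellman
operator and $\Phi\in\mathcal{C}$. Let $\T_{t,T}^{H}\Phi(x)$ be the supremum of
$E[\Phi(X_{T})-\int_{t}^{T}f(p_{s},s,X_{s})ds]$ over all control systems
$dX_{s}=b(p_{s},s,X_{s})^{1/2}dW_{s}$ with $X_{t}=x$. Then $\T_{t,T}^{H}\Phi(x)$ is a
viscosity solution of (\ref{pde}) with $H$ in place of $F$. It lies above every
subsolution and below every supersolution.
\end{theorem}

The operators $\T_{s,t}^{H}$ are monotone and convex, preserve constants, and
satisfy $\T_{r,s}^{H}\T_{s,t}^{H}=\T_{r,t}^{H}$. The control representation also
gives
\begin{equation}
\T_{s,t}^{H}\Phi(x)-\T_{s,t}^{H}\Psi(x)\leq\hE[(\Phi-\Psi)(x+B_{t-s})].
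\label{dom}
\end{equation}

\begin{theorem}
\label{KS} (\cite{KS}, \cite{Wang}) Let $v$ be bounded and continuous on an open
set $O\subset\R\times\R^{d}$, and suppose that
$\partial_{t}v+G(D_{x}^{2}v)\geq0\geq\partial_{t}v-G(-D_{x}^{2}v)$ in the viscosity
sense. Then $v$ is H\"{o}lder continuous on each compact $O^{\prime}\subset O$,
with exponent and norm controlled by $\lambda$, $d$, $O$, $O^{\prime}$ and
$\sup|v|$.
\end{theorem}

\begin{proposition}
\label{limit} Let $H_{n}$ be regular Bellman operators converging to $F$
monotonically and locally uniformly, and let $\Phi\in\mathcal{C}$. Then
$v_{n}(t,x)=\T_{t,T}^{H_{n}}\Phi(x)$ converges locally uniformly on
$[0,T]\times\R^{d}$ to a viscosity solution of (\ref{pde}).
\end{proposition}

\begin{proof}
The functions $v_{n}$ are defined for all $t\leq T$ and are monotone in $n$. By
(\ref{dom}) they lie between $-\hE[-\Phi(x+B_{T-t})]$ and $\hE[\Phi(x+B_{T-t})]$.
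This gives a uniform growth bound and equicontinuity at $t=T$. Since
$-G(-A)\leq H_{n}(A,t,x)\leq G(A)$, Theorem \ref{KS} gives equicontinuity for $t<T$.
The convergence is therefore locally uniform, and the limit is a solution by
the stability of viscosity solutions.
\end{proof}

\begin{proposition}
\label{krylov} (Krylov's estimate) Let $d\leq3$. There is a constant
$K=K(\lambda)$ with the following property. If $X$ is a continuous martingale in
$\R^{d}$ with $d\langle X\rangle_{t}/dt\in\Gamma$, and $g\geq0$ is Borel and periodic,
then
\[
E\Big[\int_{0}^{1}g(t,X_{t})dt\Big]\leq K\Vert g\Vert_{4}.
\]
\end{proposition}

\begin{proof}
Cut $[0,1]$ at the successive times at which $X$ has moved a distance $1$. By
Section 2.2 of \cite{K80}, the conditional expectation of the integral over one
piece is at most a constant times the $L^{d+1}$ norm of $g$ on the product of
$[0,1]$ and a unit ball. This norm is at most a constant times $\Vert g\Vert_{4}$.
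The expected number of pieces is at most $1+E[\tr\langle X\rangle_{1}]$.
\end{proof}

\section{Explicit construction of the coefficients}

In this section $z=(z_{0},z_{1},z_{2})\in\R^{3}$ and $D_{j}=\partial_{z_{j}}^{2}$ for
$j=1,2$. We treat two cases at once. In the \emph{parabolic case} $z=(t,x)$ and
$D_{0}=\partial_{t}$. In the \emph{elliptic case} $D_{0}=\partial_{z_{0}}^{2}$. The
formal adjoint of $D_{j}$ is $s_{j}D_{j}$, where $s_{0}=-1$ in the parabolic case and
$s_{j}=1$ otherwise.

For an operator $L=D_{0}+a^{1}D_{1}+a^{2}D_{2}$, a density $\rho$ and a function $u$,
put
\[
J=(\rho,\rho a^{1},\rho a^{2}),\qquad M=(D_{0}u,D_{1}u,D_{2}u).
\]
Then $L^{\ast}\rho=\sum_{j}s_{j}D_{j}J_{j}$ and $\rho Lu=J\cdot M$. We begin with
constant pairs $(J,M)$.

\subsection{Splitting of constant states}

\begin{definition}
A state is a pair $\sigma=(J,M)\in(0,\infty)^{3}\times\R^{3}$ such that
\[
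\tau(M):=-(M_{0}+M_{1}+M_{2})>0.
\]
It is settled if $J\cdot M\leq0$, and normalized if $J\cdot M=1$. The states
$(\alpha J,\alpha^{\prime}M)$ with $\alpha,\alpha^{\prime}>0$ are said to be equivalent
to $\sigma$. We write $N_{j}=J_{j}M_{j}$.
\end{definition}

\begin{definition}
Let $i\in\{0,1,2\}$. An $i$-splitting is a decomposition
$\sigma=\theta\sigma^{\prime}+(1-\theta)\sigma^{\prime\prime}$ into states, with
$0<\theta<1$, such that
\[
J_{i}^{\prime}=J_{i}^{\prime\prime},\qquad M_{j}^{\prime}=M_{j}^{\prime\prime}
\ \text{ for }j\neq i.
\]
We say that $\sigma$ reduces to a set of states if finitely many successive
splittings turn it into states each of which is settled or equivalent to a
member of the set.
\end{definition}

In a splitting, $(J^{\prime}-J^{\prime\prime})\cdot(M^{\prime}-M^{\prime\prime})=0$, so
$J\cdot M$ is affine along the segment $[\sigma^{\prime},\sigma^{\prime\prime}]$.
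Equivalences and permutations of the three indices carry splittings to
splittings with the same weight $\theta$. In particular reduction is transitive.

\begin{lemma}
\label{step} Let $(J,M)$ and $(\bar{J},\bar{M})$ be normalized states with
$\bar{M}_{j}=M_{j}$ for $j\neq i$. Assume that
\[
\bar{J}_{j}<J_{j}\ \text{ for }j=0,1,2,\qquad\bar{J}_{i}\tau(\bar{M})<J_{i}\tau(M).
\]
Then $(J,M)$ has an $i$-splitting in which $\sigma^{\prime}$ is equivalent to
$(\bar{J},\bar{M})$ and $\sigma^{\prime\prime}$ is settled.
\end{lemma}

\begin{proof}
Choose $r>1$ so that the four inequalities still hold with $r\bar{J}$ in place of
$\bar{J}$. Set $\theta=r\bar{J}_{i}/J_{i}\in(0,1)$ and
\[
\sigma^{\prime}=(r\bar{J}/\theta,\bar{M}),\qquad
\sigma^{\prime\prime}=\frac{1}{1-\theta}(J-r\bar{J},M-\theta\bar{M}).
\]
The choice of $r$ makes $\sigma^{\prime\prime}$ a state. We have
$J_{i}^{\prime}=J_{i}^{\prime\prime}=J_{i}$, and
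$M_{j}^{\prime}=M_{j}^{\prime\prime}=M_{j}$ for $j\neq i$, so this is an $i$-splitting of
$(J,M)$. Since the product is affine along it,
$1=r+(1-\theta)J^{\prime\prime}\cdot M^{\prime\prime}$. Hence
$J^{\prime\prime}\cdot M^{\prime\prime}<0$.
\end{proof}

For $p\in\{0,1,2\}$, let $\Sigma_{p}$ be the set of normalized states with $M_{p}>0$
and $M_{p}+M_{j}<0$ for both indices $j\neq p$.

\begin{lemma}
\label{move} Let $\sigma,\bar{\sigma}\in\Sigma_{p}$ satisfy $|\bar{N}_{j}|<|N_{j}|$ for
$j=0,1,2$. Then $\sigma$ reduces to $\bar{\sigma}$.
\end{lemma}

\begin{proof}
Replacing $\bar{\sigma}$ by $(\bar{J}/\alpha,\alpha\bar{M})$ with $\alpha$ large, we
may assume that $|\bar{M}_{j}|\geq|M_{j}|$ for all $j$. Pass from $M^{(0)}=M$ to
$M^{(3)}=\bar{M}$ by changing one entry at a time, the entry $p$ last. Define
\[
N^{(m)}=N+\frac{m}{3}(\bar{N}-N),\qquad J_{j}^{(m)}=N_{j}^{(m)}/M_{j}^{(m)},
\qquad m=0,1,2,3.
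\]
All four states $(J^{(m)},M^{(m)})$ lie in $\Sigma_{p}$. At each step every $|N_{j}|$
decreases strictly and no $|M_{j}|$ decreases. Thus every $J_{j}$ decreases
strictly.

Consider the step that changes $M_{i}$. The number $\mu=-\sum_{j\neq i}M_{j}$ is
unchanged in this step, and it is positive by the definition of $\Sigma_{p}$. In
the product
\[
J_{i}\tau(M)=|N_{i}|\Big(\frac{\mu}{|M_{i}|}-\mathrm{sgn}\,M_{i}\Big)
\]
both factors are positive, the first decreases strictly, and the second does
not increase. So Lemma \ref{step} applies to each of the three steps.
\end{proof}

We use the following five normalized states.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c}
& J & M & N\\ \hline
\sigma^{\ast} & (\frac{3}{4},\frac{27}{2},\frac{11}{40}) & (-2,1,-40) &
(-\frac{3}{2},\frac{27}{2},-11)\\
\sigma^{0} & (\frac{1}{2},12,\frac{1}{4}) & (-2,1,-40) & (-1,12,-10)\\
\sigma^{1} & (\frac{1}{2},23,\frac{1}{20}) & (-40,1,-40) & (-20,23,-2)\\
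\sigma^{2} & (\frac{1}{2},1,\frac{9}{20}) & (36,1,-40) & (18,1,-18)\\
\sigma^{3} & (\frac{5}{12},\frac{1}{20},\frac{3}{10}) & (36,-40,-40) & (15,-2,-12)
\end{array}
\]
A \emph{seed} is a state equivalent to a permutation of $\sigma^{0}$. A
\emph{pre-seed} is a state equivalent to a permutation of $\sigma^{\ast}$.

\begin{proposition}
\label{loop} We have
\begin{description}
\item[(i)] Every seed reduces to the set of pre-seeds;
\item[(ii)] Every pre-seed has a $0$-splitting in which $\sigma^{\prime}$ is a seed
and $\sigma^{\prime\prime}$ is settled.
\end{description}
\end{proposition}

\begin{proof}
For (i) it suffices to treat $\sigma^{0}$. The identity
$\sigma^{0}=\frac{1}{2}\sigma^{1}+\frac{1}{2}\sigma^{2}$ is a $0$-splitting.

Exchanging the indices $0$ and $2$ in $\sigma^{\ast}$ gives a pre-seed in $\Sigma_{1}$
with $N=(-11,\frac{27}{2},-\frac{3}{2})$. The state $\sigma^{1}\in\Sigma_{1}$ reduces to
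it by Lemma \ref{move}.

Next, $\sigma^{2}$ reduces to $\sigma^{3}$ by Lemma \ref{step} with $i=1$. Indeed all
entries of $J$ decrease, and $J_{1}\tau(M)$ drops from $3$ to $44/20$. Exchanging
the indices $0$ and $1$ in $\sigma^{\ast}$ gives a pre-seed in $\Sigma_{0}$ with
$N=(\frac{27}{2},-\frac{3}{2},-11)$. The state $\sigma^{3}\in\Sigma_{0}$ reduces to it by
Lemma \ref{move}. This proves (i).

The pair $\sigma^{\ast},\sigma^{0}$ satisfies the assumptions of Lemma \ref{step} for
each of the three values of $i$. This gives (ii).
\end{proof}

\begin{remark}
Lemma \ref{move} can only decrease $\sum_{j}|N_{j}|$. The loss is made good by the
first splitting, where $N_{0}$ takes both signs and this sum rises from $23$ to
$45$ and $37$. This is the step that needs three variables.
\end{remark}

Fix the splittings of Proposition \ref{loop} for all six permutations. Up to
equivalence they involve finitely many states. \emph{From now on
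$\lambda\in(0,1)$ is chosen so that all these states belong to}
\[
\mathcal{O}=\{(J,M):\tau(M)>0,\ 0<\lambda J_{j}<J_{l}\text{ for all }j,l\}.
\]
This set is open, convex and invariant under equivalence. We also fix $q<1$
larger than the six weights $\theta$ in Proposition \ref{loop}(ii).

\subsection{Approximating linear equations}

A box is a product of three compact intervals of positive length. The state of
a pair of smooth functions $J:\R^{3}\rightarrow\R^{3}$, $u:\R^{3}\rightarrow\R$ at the
point $z$ is $(J(z),(D_{0}u,D_{1}u,D_{2}u)(z))$.

\begin{lemma}
\label{wave} Suppose that $(J,u)$ has the constant state $\sigma$ on a box $Q$. Let
$\sigma=\theta\sigma^{\prime}+(1-\theta)\sigma^{\prime\prime}$ be an $i$-splitting with
$\sigma^{\prime},\sigma^{\prime\prime}\in\mathcal{O}$, and let $\eta>0$. For every
sufficiently small $\varepsilon>0$ one can add to $J$ and $u$ smooth functions,
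compactly supported in the interior of $Q$, so that:
\begin{description}
\item[(a)] $\sum_{j}s_{j}D_{j}J_{j}$ and $\int_{Q}J\,dz$ are unchanged, and $u$ changes by
at most $\eta$;
\item[(b)] On $Q$ the new state lies in $\mathcal{O}$ and within distance $1$ of
$[\sigma^{\prime},\sigma^{\prime\prime}]$;
\item[(c)] There are finitely many disjoint boxes in the interior of $Q$, covering
$Q$ up to measure $\eta$, on each of which the new state is identically
$\sigma^{\prime}$ or identically $\sigma^{\prime\prime}$;
\item[(d)] On the boxes with state $\sigma^{\prime}$ we have
$z_{i}/\varepsilon\in\lbrack0,\theta]+\Z$.
\end{description}
\end{lemma}

\begin{proof}
Fix a small $\nu>0$. By mollifying a step function we get a smooth periodic
$h:\R\rightarrow\lbrack-\theta,1-\theta]$ with mean zero, equal to $1-\theta$ on
$[\nu,\theta-\nu]$ and to $-\theta$ on $[\theta+\nu,1-\nu]$. Let $k\in\{1,2\}$ be the
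order of $D_{i}$, and let $\tilde{h}$ be a periodic function whose $k$-th derivative
is $h$. Take a box $Q^{\prime}$ in the interior of $Q$. Let $\chi$ be a smooth cutoff
with values in $[0,1]$, supported in the interior of $Q$ and equal to $1$ near
$Q^{\prime}$. For $\phi=\varepsilon^{k}\chi(z)\tilde{h}(z_{i}/\varepsilon)$ we have
\[
D_{i}\phi=\chi(z)h(z_{i}/\varepsilon)+O(\varepsilon),\qquad
D_{j}\phi=O(\varepsilon)\ \text{ for }j\neq i,
\]
and the error terms vanish on $Q^{\prime}$.

Add $(M_{i}^{\prime}-M_{i}^{\prime\prime})\phi$ to $u$. For each $j\neq i$, add
$(J_{j}^{\prime}-J_{j}^{\prime\prime})D_{i}\phi$ to $J_{j}$ and subtract
$s_{i}s_{j}(J_{j}^{\prime}-J_{j}^{\prime\prime})D_{j}\phi$ from $J_{i}$. Since
$D_{i}D_{j}\phi=D_{j}D_{i}\phi$ and $\phi$ has compact support, (a) holds for small
$\varepsilon$. The new state is
\[
\sigma+\chi(z)h(z_{i}/\varepsilon)(\sigma^{\prime}-\sigma^{\prime\prime})+O(\varepsilon).
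\]
Its main part lies on the segment
$[\sigma^{\prime},\sigma^{\prime\prime}]\subset\mathcal{O}$, which gives (b).

On $Q^{\prime}$ the new state equals $\sigma^{\prime}$ where
$z_{i}/\varepsilon\in\lbrack\nu,\theta-\nu]+\Z$, and equals $\sigma^{\prime\prime}$ where
$z_{i}/\varepsilon\in\lbrack\theta+\nu,1-\nu]+\Z$. The total measure of these boxes
tends to $(1-4\nu)|Q^{\prime}|$ as $\varepsilon\rightarrow0$. So (c) and (d) hold if
$\nu$ and $|Q\setminus Q^{\prime}|$ were chosen small enough.
\end{proof}

Set $\varphi(x_{1},x_{2})=x_{1}^{2}-40x_{2}^{2}$ and
\[
u_{0}(z)=\left\{
\begin{array}{ll}
4(1-z_{0})+\varphi(z_{1},z_{2}) & \text{in the parabolic case,}\\
-2z_{0}^{2}+\varphi(z_{1},z_{2}) & \text{in the elliptic case.}
\end{array}
\right.
\]
In both cases $(D_{0}u_{0},D_{1}u_{0},D_{2}u_{0})=(-4,2,-80)$.

\begin{theorem}
\label{scheme} For each $\delta>0$ there are closed periodic sets
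$\R=S_{0}\supset S_{1}\supset\cdots$ and smooth periodic functions $\rho_{n}>0$,
$a_{n}^{1},a_{n}^{2}\in\lbrack\lambda,\lambda^{-1}]$ and $w_{n}\in\lbrack-1,1]$ on $\R^{3}$
with the following properties, where $u_{n}=u_{0}+w_{n}$ and
$L_{n}=D_{0}+a_{n}^{1}D_{1}+a_{n}^{2}D_{2}$.
\begin{description}
\item[(1)] $S_{n+1}$ lies in the interior of $S_{n}$, and
$|S_{n}\cap\lbrack0,1]|\leq q^{n}$;
\item[(2)] If $m\geq n$ and $z_{0}\notin S_{n}$, then $a_{m}^{j}(z)=a_{n}^{j}(z)$ and
$u_{m}(z)=u_{n}(z)$;
\item[(3)] $L_{n}^{\ast}\rho_{n}=0$ and
$\int_{[0,1]^{3}}\rho_{n}(1,a_{n}^{1},a_{n}^{2})dz=(1,24,\frac{1}{2})$;
\item[(4)] $\rho_{n}=1$ and $w_{n}=0$ when $z_{0}\in\Z$;
\item[(5)] $(D_{0}+D_{1}+D_{2})u_{n}\leq0$ on $\R^{3}$;
\item[(6)] $\Vert(L_{n}u_{n})^{+}I_{\{z_{0}\notin S_{n}\}}\Vert_{4}\leq\delta$.
\end{description}
\end{theorem}

\begin{proof}
We construct smooth pairs $(J^{n},u_{n})$ on $[0,1]^{3}$ with states in $\mathcal{O}$,
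and put $\rho_{n}=J_{0}^{n}$ and $a_{n}^{j}=J_{j}^{n}/J_{0}^{n}$. Each pair comes with a
finite union $U_{n}$ of disjoint boxes, on each of which its state is a constant
seed. The set $S_{n}$ is the periodic extension of the projection of $U_{n}$ on the
$z_{0}$-axis. We start with $J^{0}=(1,24,\frac{1}{2})$, the function $u_{0}$ and
$U_{0}=[0,1]^{3}$. The state is then $2\sigma^{0}$.

Step 1. Suppose that $(J^{n},u_{n})$ and $U_{n}$ are given. In each box of $U_{n}$ we
carry out the splittings of Proposition \ref{loop}(i) by means of Lemma
\ref{wave}. Each splitting is applied in the boxes that the previous one has
produced. After finitely many applications we have finitely many disjoint boxes,
each carrying a settled state or a pre-seed.

Step 2. In every box carrying a pre-seed we apply Lemma \ref{wave} to the
$0$-splitting of Proposition \ref{loop}(ii), with the same $\varepsilon$ in all
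boxes. Let $(J^{n+1},u_{n+1})$ be the result, and let $U_{n+1}$ be the union of the
new boxes carrying seeds. It lies in the interior of $U_{n}$. By (d),
\[
S_{n+1}\subset S_{n}\cap\varepsilon([0,\bar{\theta}]+\Z),
\]
where $\bar{\theta}<q$ is the largest of the six weights. The set
$S_{n}\cap\lbrack0,1]$ is a finite union of intervals. Hence
$|S_{n+1}\cap\lbrack0,1]|\leq q|S_{n}\cap\lbrack0,1]|$ for small $\varepsilon$.

Step 3. The set $U_{n}\setminus U_{n+1}$ consists of boxes with settled states and
of the parts left uncovered in (c). None of these is modified afterwards. On a
settled box, $L_{n+1}u_{n+1}=J\cdot M/J_{0}\leq0$. On an uncovered part, (b) bounds
$|L_{n+1}u_{n+1}|$ independently of the number $\eta$ used in that application,
while the measure of the part is at most $\eta$. Choosing these numbers
successively, we can therefore ensure that
\[
\int_{U_{n}\setminus U_{n+1}}\big((L_{n+1}u_{n+1})^{+}\big)^{4}dz\leq2^{-n-1}\delta^{4},
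\qquad|u_{n+1}-u_{n}|\leq2^{-n-1}.
\]

All modifications are compactly supported in $(0,1)^{3}$, so $J^{n}$ and
$w_{n}=u_{n}-u_{0}$ extend to smooth periodic functions satisfying (4). Property (1)
comes from Step 2, and (2) holds because the later modifications take place in
$U_{n}$. Property (3) follows from (a). Property (5) and the bounds on $a_{n}^{j}$
hold because the states lie in $\mathcal{O}$. Summing the estimates of Step 3 gives
(6) and $|w_{n}|\leq1$.
\end{proof}

The constant $\lambda$ does not depend on $\delta$. We may thus take
$\delta=1/K$, with $K$ from Proposition \ref{krylov}, and we do so for the rest of
the paper. We also put $S=\bigcap_{n}S_{n}$, a closed set of measure zero.

\section{Nonuniqueness of weak solutions in the plane}

\begin{theorem}
\label{weak} There is a periodic Borel map $a$ from $\R\times\R^{2}$ to the diagonal
$2\times2$ matrices, with $\lambda I\leq a\leq\lambda^{-1}I$, such that:
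\begin{description}
\item[(i)] For a closed null set $S\subset\R$, the map $a$ is $C^{\infty}$ on
$(\R\setminus S)\times\R^{2}$ and equals $I$ on $S\times\R^{2}$. In particular
$a(t,\cdot)$ is smooth for every $t$;
\item[(ii)] For every $(s,x)$, equation (\ref{sde}) has two weak solutions $X$ and
$\tilde{X}$ such that, for each integer $m\geq s$,
\[
E[\varphi(X_{m+1})-\varphi(X_{m})]\geq7,\qquad
E[\varphi(\tilde{X}_{m+1})-\varphi(\tilde{X}_{m})]\leq5.
\]
\end{description}
\end{theorem}

\begin{proof}
Take the parabolic case of Theorem \ref{scheme}, and let $k$ be a positive
integer to be fixed in Step 1. Replace $\rho_{n}$ and $a_{n}^{j}$ by their values at
$(k^{2}t,kx)$, replace $w_{n}$ by $k^{-2}w_{n}(k^{2}t,kx)$, and replace $S_{n}$ by
$k^{-2}S_{n}$. Properties (1)--(6) are preserved, and the coefficients now have
period $1/k$ in each space variable.

Write $a_{n}=\mathrm{diag}(a_{n}^{1},a_{n}^{2})$. Define $a=a_{n}$ for $t\notin S_{n}$ and
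$a=I$ for $t\in S$. By (2) this is consistent, and (i) holds. Define also
\[
\tilde{a}_{n}(t,x)=a_{n}(t,x)\ \text{ if }t\notin S_{n},\qquad
\tilde{a}_{n}(t,x)=I\ \text{ if }t\in S_{n}.
\]
For fixed $n$, both $a_{n}$ and $\tilde{a}_{n}$ are Lipschitz in $x$ uniformly in $t$.
Let $X^{n}$ and $\tilde{X}^{n}$ be the strong solutions of (\ref{sde}) with these
coefficients.

Step 1. For $t\leq1$ put $g_{n}(t,x)=E[\varphi(X_{1}^{n})\mid X_{t}^{n}=x]-\varphi(x)$.
This is the smooth solution of
\[
L_{n}g_{n}=-(2a_{n}^{1}-80a_{n}^{2}),\qquad g_{n}(1,\cdot)=0,
\]
and it has period $1/k$ in each space variable. Multiply by $\rho_{n}$ and
integrate over $[0,1]^{3}$. By (3) and (4),
\[
\int_{[0,1]^{2}}g_{n}(0,x)dx=2\cdot24-80\cdot\frac{1}{2}=8.
\]
The function $g_{n}+\varphi$ solves $L_{n}v=0$, and it is bounded on
$(-1,1)\times(-2,2)^{2}$ independently of $n$ and $k$. By Theorem \ref{KS}, the
oscillation of $g_{n}(0,\cdot)$ on $[0,1/k]^{2}$ tends to zero as
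$k\rightarrow\infty$, uniformly in $n$. We fix $k$ so large that
\begin{equation}
E[\varphi(X_{1}^{n})\mid X_{0}^{n}=x]\geq\varphi(x)+7\quad\text{for all }n,x.
\label{seven}
\end{equation}

Step 2. By (5) we have
\[
\partial_{t}u_{n}+\tr[\tilde{a}_{n}D_{x}^{2}u_{n}]\leq(L_{n}u_{n})^{+}I_{\{t\notin S_{n}\}}.
\]
By (4), $u_{n}(1,\cdot)=\varphi$ and $u_{n}(0,\cdot)=\varphi+4$. It\^{o}'s formula,
(6) and Proposition \ref{krylov} give
\begin{equation}
E[\varphi(\tilde{X}_{1}^{n})\mid\tilde{X}_{0}^{n}=x]\leq\varphi(x)+4+K\delta
=\varphi(x)+5. \label{five}
\end{equation}

Step 3. Start both processes at $(s,x)$. By periodicity in time and the Markov
property, (\ref{seven}) and (\ref{five}) yield the inequalities of (ii) for $X^{n}$
and $\tilde{X}^{n}$. The coefficients are uniformly bounded, so the laws are tight
and the fourth moments are bounded on finite time intervals. Along a subsequence
the laws converge, and the limits satisfy the same inequalities.

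It remains to identify the limits. Let $f\in C_{c}^{\infty}(\R^{2})$ and
$s\leq t_{1}<t_{2}$. Let $\xi$ be a bounded continuous function of the path up to
time $t_{1}$. Since $a(t,\cdot)$ is continuous for every $t$, the functional
\[
y\longmapsto\xi(y)\Big(f(y_{t_{2}})-f(y_{t_{1}})-\int_{t_{1}}^{t_{2}}
\tr[a(t,y_{t})D^{2}f(y_{t})]dt\Big)
\]
is bounded and continuous on path space. We have $a_{n}=\tilde{a}_{n}=a$ for
$t\notin S_{n}$, so its expectation along $X^{n}$ or $\tilde{X}^{n}$ is $O(q^{n})$. Both
limits therefore solve the martingale problem for $a$, and they are the laws of
weak solutions of (\ref{sde}).
\end{proof}

\begin{remark}
The two solutions have different marginals. Hence the Fokker-Planck equation
for $a$ has two probability solutions starting from each Dirac mass. Pathwise
uniqueness fails too, by the Yamada-Watanabe theorem. Adding independent
Brownian coordinates extends the example to every $d\geq2$, while weak uniqueness
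is known for $d=1$ \cite{SV}.
\end{remark}

\section{Nonlinear Feynman-Kac formula and comparison principle}

\subsection{Representation of the largest solution}

We first record the part of the Feynman-Kac formula that holds for every
generator $F$. Define the cost of the volatility $\gamma\in\Gamma$ by
\[
\ell(\gamma,t,x)=\sup_{A\in\Sym_{d}}\Big\{\frac{1}{2}\tr[\gamma A]-F(A,t,x)\Big\}
\in\lbrack0,\infty].
\]
With $X_{s}^{t,x}=x+B_{s}-B_{t}$, set
\begin{equation}
\overline{v}(t,x)=\sup_{P\in\mathcal{P}}E_{P}\Big[\Phi(X_{T}^{t,x})
-\int_{t}^{T}\ell(\gamma_{s},s,X_{s}^{t,x})ds\Big]. \label{value}
\end{equation}
The proof below uses Krylov's truncation (see \cite{K18})
\begin{equation}
F^{n}(A,t,x)=\max\{F(A,t,x),G(A)-n\}, \label{upper}
\end{equation}
together with a standard compactness argument.

\begin{theorem}
\label{FK} Let $F$ be a generator and $\Phi\in\mathcal{C}$. Then each $F^{n}$ is a
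regular Bellman operator, and $\T_{t,T}^{F^{n}}\Phi(x)$ decreases to
$\overline{v}(t,x)$. The function $\overline{v}$ is a viscosity solution of
(\ref{pde}) and lies above every subsolution.
\end{theorem}

\begin{proof}
The convex functions $F^{n}$ decrease in $n$, and they equal $F$ on any bounded set
of matrices once $n$ is large. By (\ref{room}), $F^{n}=G-n$ for
$|A|\geq R_{n}:=2n/\lambda$.

Define $\ell^{n}$ from $F^{n}$ as $\ell$ was defined from $F$. Since $F^{n}\leq G$, it
is infinite outside $\Gamma$. For $\gamma\in\Gamma$, the function
$\frac{1}{2}\tr[\gamma A]-G(A)$ is nonpositive and positively homogeneous, so the
supremum defining $\ell^{n}$ may be restricted to $|A|\leq R_{n}$. By (H3), $\ell^{n}$
is therefore bounded and uniformly continuous on $\Gamma\times\R\times\R^{d}$.
Convex duality gives
\[
F^{n}(A,t,x)=\max_{\gamma\in\Gamma}\Big\{\frac{1}{2}\tr[\gamma A]-\ell^{n}(\gamma,t,x)\Big\}.
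\]
Thus $F^{n}$ is a regular Bellman operator, and $\T_{t,T}^{F^{n}}\Phi(x)$ is given by
(\ref{value}) with $\ell^{n}$ in place of $\ell$. Moreover $\ell^{n}\uparrow\ell$.

For $P\in\mathcal{P}$, measurable selection and approximation by simple processes
give
\[
E_{P}\Big[\int_{t}^{T}\ell^{n}(\gamma_{s},s,X_{s}^{t,x})ds\Big]
=\sup_{\eta}E_{P}\Big[\frac{1}{2}\int_{t}^{T}\tr[\eta_{s}d\langle B\rangle_{s}]
-\int_{t}^{T}F^{n}(\eta_{s},s,X_{s}^{t,x})ds\Big],
\]
where $\eta$ runs over the $\Sym_{d}$-valued processes with entries in
$M_{G}^{0}(0,T)$. The random variables on the right belong to
$L_{G}^{1}(\Omega_{T})$, so the left side is lower semicontinuous in $P$. Hence the
expected rewards with costs $\ell^{n}$ form a decreasing sequence of upper
semicontinuous functions on the compact set $\mathcal{P}$. Their maxima decrease to
the maximum of their limit, which is $\overline{v}(t,x)$ by monotone convergence.

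By Proposition \ref{limit}, $\overline{v}$ is a viscosity solution. A subsolution for
$F$ is also a subsolution for $F^{n}\geq F$. By Theorem \ref{bellman} it lies below
each $\T_{t,T}^{F^{n}}\Phi$, and so below $\overline{v}$.
\end{proof}

\subsection{Failure of the comparison principle}

We can now prove the main result.

\begin{theorem}
\label{main} Let $d=2$ and $T=1$. There is a generator
$F\in C^{\infty}(\Sym_{2}\times\R\times\R^{2})$, periodic in $(t,x)$, such that:
\begin{description}
\item[(i)] For some $\kappa>0$, equation (\ref{pde}) with $\Phi=\kappa\varphi$ has,
besides $\overline{v}$, a viscosity solution $\underline{v}$ satisfying
\[
\underline{v}(0,x)\leq\overline{v}(0,x)-\kappa\quad\text{for all }x\in\R^{2};
\]
\item[(ii)] For some $\Phi\in C_{c}^{\infty}(\R^{2})$, equation (\ref{pde}) has two
distinct bounded viscosity solutions.
\end{description}
\end{theorem}

\begin{proof}
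We use the objects from the proof of Theorem \ref{weak}.

Step 1. We define $F$. Choose smooth periodic functions $\zeta_{n}(t)$ with
$I_{S_{n+1}}\leq\zeta_{n}\leq I_{S_{n}}$, and put $\psi=\sum_{n\geq0}\zeta_{n}$. Then $\psi$
is smooth outside $S$, $\psi\geq n$ on $S_{n}$, and
$\Vert\psi\Vert_{4}\leq\sum_{n}q^{n/4}<\infty$. Set
\[
\kappa=K(\Vert\psi\Vert_{4}+2).
\]
Let $e=L_{n}u_{n}$ for $t\notin S_{n}$. By (2) and (6) this defines a smooth periodic
function on $\{t\notin S\}$ with $\Vert e^{+}\Vert_{4}\leq\delta$. Fix a smooth convex
function $\beta$ on $\R$ with
\[
(r-1)^{+}\leq\beta(r)\leq r^{+},
\]
for instance a mollification of $(r-\frac{1}{2})^{+}$. Then $0\leq\beta^{\prime}\leq1$.
Put $c=\psi+1+\beta(\kappa e)$ for $t\notin S$, and $c=\infty$ for $t\in S$. We have
\begin{equation}
c\geq\kappa e\ \text{ for }t\notin S,\qquad c\geq n\ \text{ for }t\in S_{n},\qquad
K\Vert c+1\Vert_{4}\leq\kappa+K\kappa\delta=2\kappa. \label{cost}
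\end{equation}
With the convention $\beta(-\infty)=0$, define
\begin{equation}
F(A,t,x)=\tr[A]+\beta\big(\tr[(a(t,x)-I)A]-c(t,x)\big). \label{defF}
\end{equation}

This function is smooth where $t\notin S$. Each $S_{n}$ is a neighbourhood of $S$
and $a$ is bounded, so (\ref{cost}) shows that $F=\tr[A]$ near every point $(A,t,x)$
with $t\in S$. Hence $F$ is $C^{\infty}$ everywhere. It is convex in $A$, periodic
in $(t,x)$, and zero at $A=0$. Its derivative in $A$ is a convex combination of $I$
and $a$. Thus (H1)--(H3) hold.

Step 2. We bound $\overline{v}$ from below for $\Phi=\kappa\varphi$. Since
$\beta(r)\geq r-1$,
\begin{equation}
F(A,t,x)\geq\tr[a(t,x)A]-c(t,x)-1, \label{minor}
\end{equation}
that is, $\ell(2a(t,x),t,x)\leq c(t,x)+1$. Let $X$ be the first weak solution of
Theorem \ref{weak}, started at $(0,x)$. The law of $X-x$ belongs to $\mathcal{P}$.
By Proposition \ref{krylov} and (\ref{cost}),
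\begin{equation}
\overline{v}(0,x)\geq E\Big[\Phi(X_{1})-\int_{0}^{1}(c(t,X_{t})+1)dt\Big]
\geq\Phi(x)+7\kappa-2\kappa. \label{big}
\end{equation}

Step 3. We construct the second solution. Define
\begin{equation}
F_{n}(A,t,x)=\tr[A]+(1-\zeta_{n}(t))\,\beta\big(\tr[(a(t,x)-I)A]-c(t,x)\big).
\label{lower}
\end{equation}
We have $\beta(r)=\max_{0\leq p\leq1}\{pr-\beta^{\ast}(p)\}$, where the conjugate
$\beta^{\ast}$ is continuous on $[0,1]$. Therefore
\[
F_{n}=\max_{0\leq p\leq1}\Big\{\tr\big[\big(I+p(1-\zeta_{n})(a-I)\big)A\big]
-(1-\zeta_{n})\big(pc+\beta^{\ast}(p)\big)\Big\}.
\]
The factor $1-\zeta_{n}$ vanishes near $S$, and the products containing it are
understood to be zero there. So the coefficients are smooth and periodic in
$(t,x)$, and $F_{n}$ is a regular Bellman operator. The sequence $F_{n}$ increases.
By (\ref{cost}), $F_{n}=F$ on any bounded set of matrices once $n$ is large. By
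Proposition \ref{limit},
\[
\underline{v}(t,x):=\lim_{n\rightarrow\infty}\T_{t,1}^{F_{n}}\Phi(x)
\]
is a viscosity solution of (\ref{pde}).

We claim that the smooth function $U=\kappa u_{n+1}$ is a supersolution for $F_{n}$.
Its terminal value is $\Phi$. Put $h=\partial_{t}U+\Delta U$, so that $h\leq0$ by (5).
For $t\in S_{n+1}$ we have $\partial_{t}U+F_{n}(D_{x}^{2}U,t,x)=h\leq0$. For
$t\notin S_{n+1}$ we have $\tr[(a-I)D_{x}^{2}U]=\kappa e-h$. Using
$0\leq\beta(r)\leq r^{+}$ and (\ref{cost}), we get
\[
\partial_{t}U+F_{n}(D_{x}^{2}U,t,x)\leq h+(\kappa e-h-c)^{+}=\max\{h,\kappa e-c\}\leq0.
\]
This proves the claim. Theorem \ref{bellman} now gives
$\T_{0,1}^{F_{n}}\Phi\leq U(0,\cdot)=\Phi+4\kappa$. Hence
$\underline{v}(0,\cdot)\leq\Phi+4\kappa$, and (i) follows from (\ref{big}).

Step 4. Let $\Phi_{R}(x)=\chi(x/R)\Phi(x)$, where $\chi\in C_{c}^{\infty}(\R^{2})$ takes
values in $[0,1]$ and equals $1$ near $0$. The limits of $\T_{t,1}^{F^{n}}\Phi_{R}$ and
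$\T_{t,1}^{F_{n}}\Phi_{R}$ are bounded viscosity solutions with terminal value
$\Phi_{R}$. By (\ref{dom}), their values at $(0,0)$ differ from $\overline{v}(0,0)$ and
$\underline{v}(0,0)$, respectively, by at most $\hE[|\Phi-\Phi_{R}|(B_{1})]$. This is less
than $\kappa/2$ for large $R$, which proves (ii).
\end{proof}

\begin{remark}
Adding the Laplacian in further variables gives the same result for every
$d\geq2$. In control terms the theorem exhibits a Lavrentiev gap. The operator
$F_{n}$ restricts the controller only on a set of times of measure at most $q^{n}$,
yet the restriction costs at least $\kappa$ for every $n$.
\end{remark}

\begin{remark}
The factor $1+|A|$ in (\ref{modulus}) is sharp for convex equations. Let
$m:[0,\infty)\rightarr\lbrack1,\infty)$ satisfy $m(r)/r\rightarrow\infty$. Our $F$ has
linear growth in $A$ and satisfies (H3), so it obeys (\ref{modulus}) with $m(|A|)$ in
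place of $1+|A|$, for a suitable modulus $\omega$. We do not decide whether
(\ref{modulus}) itself, with an arbitrary modulus, implies comparison for
non-convex $F$.
\end{remark}

\subsection{Nonlinear expectations generated by $F$}

Let $F$ be given by (\ref{defF}). For $\Phi\in\mathcal{C}$ and $s\leq t$ define
\[
\overline{\T}_{s,t}\Phi=\lim_{n\rightarrow\infty}\T_{s,t}^{F^{n}}\Phi,\qquad
\underline{\T}_{s,t}\Phi=\lim_{n\rightarrow\infty}\T_{s,t}^{F_{n}}\Phi.
\]

\begin{theorem}
\label{two} The families $\overline{\T}$ and $\underline{\T}$ are different. Each of
them, denoted by $\T$, maps $\mathcal{C}$ to itself and has these properties:
\begin{description}
\item[(a)] $\T_{s,t}$ is monotone and convex, and preserves constants;
\item[(b)] $\T_{s,t}\Phi(x)-\T_{s,t}\Psi(x)\leq\hE[(\Phi-\Psi)(x+B_{t-s})]$;
\item[(c)] $\T_{r,s}\T_{s,t}=\T_{r,t}$ for $r\leq s\leq t$;
\item[(d)] If $\phi$ is smooth and bounded with all its derivatives, then, uniformly
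in $x$,
\[
\lim_{h\downarrow0}\frac{1}{h}\big(\T_{t,t+h}\phi(x)-\phi(x)\big)=F(D^{2}\phi(x),t,x).
\]
\end{description}
\end{theorem}

\begin{proof}
The families differ by Theorem \ref{main}. Let $\T^{n}$ be the approximating
operators. Properties (a) and (b) pass to the limit. By Proposition \ref{limit},
$\T_{s,t}^{n}\Phi\rightarrow\T_{s,t}\Phi$ locally uniformly, with a uniform polynomial
bound. So (\ref{dom}) gives
\[
|\T_{r,s}^{n}\T_{s,t}^{n}\Phi(x)-\T_{r,s}^{n}\T_{s,t}\Phi(x)|\leq
\hE\big[|\T_{s,t}^{n}\Phi-\T_{s,t}\Phi|(x+B_{s-r})\big]\rightarrow0,
\]
and (c) follows.

For (d), let $g(x)=F(D^{2}\phi(x),t,x)$ and $h\leq1$. The function $g$ is bounded with
all its derivatives. For a large constant $C$, the functions
$\phi(x)+(t+h-s)(g(x)\pm Ch)$ are a classical supersolution and subsolution for $F$
on $s\in\lbrack t,t+h]$. Their Hessians are bounded, so the same is true for $F^{n}$
and $F_{n}$ when $n$ is large. By Theorem \ref{bellman},
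$|\T_{t,t+h}\phi-\phi-hg|\leq Ch^{2}$.
\end{proof}

Used as the transition operators of a nonlinear Markov chain in the sense of
\cite{Peng2005}, the two families define different time-consistent convex
expectations. Both are dominated by $\hE$ and have the same smooth generator.

\subsection{The elliptic case}

\begin{theorem}
\label{elliptic} There are a function $F\in C^{\infty}(\Sym_{3}\times\R^{3})$ satisfying
(H1) and (H2), a ball $O\subset\R^{3}$ and a quadratic polynomial $\Phi$ such that
\[
F(D^{2}v,z)=0\ \text{ in }O,\qquad v=\Phi\ \text{ on }\partial O
\]
has two distinct viscosity solutions in $C(\bar{O})$.
\end{theorem}

\begin{proof}
Take the elliptic case of Theorem \ref{scheme}, and put
$a_{n}=\mathrm{diag}(1,a_{n}^{1},a_{n}^{2})$. Define $a$, $\kappa$, $c$, $F$, $F_{n}$ and
$F^{n}$ by the formulas above, with $z_{0}$ in place of $t$ and with $3\times3$
matrices. Let $\Phi=\kappa u_{0}$ and $O=\{|z|<R\}$.

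The Dirichlet problems for the continuous uniformly elliptic operators $F_{n}$ and
$F^{n}$ have viscosity solutions $v_{n}$ and $v^{n}$ \cite{CKLS}. By uniform
ellipticity these can be compared with $C^{2}$ subsolutions and supersolutions. In
particular they differ from $\Phi$ by at most $C(R^{2}-|z|^{2})$, with $C$ independent
of $n$. By the Krylov-Safonov estimate and stability, subsequences converge
uniformly to two solutions of the problem for $F$. It suffices to separate their
values at the origin.

As in Step 3 of Theorem \ref{main}, $\kappa u_{n+1}+\kappa$ is a supersolution for
$F_{n}$. It dominates $\Phi$, because $|w_{n+1}|\leq1$. Hence
\begin{equation}
v_{n}(0)\leq\Phi(0)+2\kappa. \label{ellow}
\end{equation}

Let $f_{n}=\min\{c,n\}+1$, a periodic Lipschitz function. We have
\[
F^{n}(A,z)\geq\tr[a_{n}(z)A]-f_{n}(z).
\]
Where $c<n$ this follows from (\ref{minor}), since $a=a_{n}$ there. Where $c\geq n$ it
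follows from (\ref{upper}).

By (3), $\rho_{n}$ is the invariant probability density of $L_{n}$ on the torus.
Proposition \ref{krylov} for the stationary diffusion and (\ref{cost}) give
$0\leq\int f_{n}\rho_{n}\leq2\kappa$. Also $\int\rho_{n}L_{n}\Phi=\kappa(-4+48-40)=4\kappa$.
By the Fredholm alternative there are a constant $m_{n}\in\lbrack2\kappa,4\kappa]$ and
a periodic $C^{2}$ function $\phi_{n}$ with
\[
L_{n}(\Phi+\phi_{n})=f_{n}+m_{n},\qquad\min\phi_{n}=0.
\]
The norms $\Vert L_{n}\phi_{n}\Vert_{4}$ are bounded. The Harnack inequality with a
right-hand side (Theorems 9.20 and 9.22 of \cite{GT}) gives $\phi_{n}\leq C_{1}$, with
$C_{1}$ independent of $n$ and $R$. Since $\tr[a_{n}]\leq3/\lambda$, the function
\[
\Phi+\phi_{n}-C_{1}+\frac{\lambda\kappa}{3}(R^{2}-|z|^{2})
\]
is a subsolution for $F^{n}$, and it is at most $\Phi$ on $\partial O$. Thus
$v^{n}(0)\geq\Phi(0)-C_{1}+\lambda\kappa R^{2}/3$. For large $R$ this is at least
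$\Phi(0)+3\kappa$, and by (\ref{ellow}) the two limits differ.
\end{proof}

\renewcommand{\refname}{\large References}
\end{document}
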